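\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp weighted bounds for arbitrary linear operators]{Sharp weighted bounds for arbitrary linear operators and their commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on the sharp dependence of weighted norms on the $A_p$ characteristic. Both hold for every bounded linear operator $T$ on $L^2(\R^n)$, with no assumption on a kernel. First, this dependence is determined by Sawyer's testing conditions on cubes. As a consequence, weak-type bounds for $T$ and $T^*$ imply the strong-type bound with no loss, and every Fourier multiplier has the same sharp bound in weak and in strong $L^2(w)$. Second, unless $T$ is a multiplication operator, each commutation with $\BMO(\R^n)$ multiplies the sharp bound by exactly
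$$
[w]_{A_p}^{\max(1,\frac1{p-1})},
$$
in the weak type as well as in the strong type. The construction behind the lower bound also shows that the sharp matrix $A_2$ exponent for the commutators of order $k$ of the Hilbert transform is $k+\frac32$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the growth, in terms of the Muckenhoupt characteristic $[w]_{A_p}$, of the weighted norms of a linear operator $T$ and of its commutators
$$
T_b^1f=bT(f)-T(bf),\qquad T_b^k=(T_b^{k-1})_b^1
$$
with real symbols $b\in\BMO(\R^n)$. Throughout, $p\in(1,\infty)$, $\sigma:=w^{1-p'}$, and
$$
\gamma:=\max(1,p'-1).
$$

For Calder\'on--Zygmund operators the sharp exponent of $[w]_{A_p}$ is $\gamma$ in the strong type \cite{H} and $1$ in the weak type \cite{HLMORSU}. For their first order commutators, Chung, Pereyra, and P\'erez found the strong-type exponent $2\gamma$ in \cite{CPP}, and P\'erez and Rivera-R\'ios obtained the weak-type bound with exponent $\max(2,p')=1+\gamma$ in \cite{PR}. Mair, Ram\'irez, and Stockdale recently proved in \cite{MRS} that this last exponent is attained by the Hilbert transform $H$ with a suitable symbol. For $p<2$ it is not attained by $\log|\cdot|$, and it exceeds the lower bound obtained in \cite{PR} by the extrapolation method of \cite{LPR}.

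These exponents follow two patterns. The strong-type bound is the larger of the weak-type bounds for the operator and its adjoint, and a commutation adds exactly $\gamma$ to the exponent. The upper bound for strong-type commutators in \cite{CPP} applies to any linear operator, but the other arguments rely on the kernel. We show that both patterns hold for all operators.

Let $T$ be a bounded linear operator on $L^2(\R^n)$. For $t\ge1$, define its sharp weak-type and strong-type bounds by
$$
\varphi_{T,p}(t):=\sup_{[w]_{A_p}\le t}\|T\|_{L^p(w)\to L^{p,\infty}(w)},\qquad
\Phi_{T,p}(t):=\sup_{[w]_{A_p}\le t}\|T\|_{L^p(w)\to L^{p}(w)}.
$$
Call a weight \emph{regular} if it is bounded above and away from zero, and define the testing bounds
$$
\tau_{T,p}(t):=\sup\frac{\|\chi_QT(\sigma\chi_Q)\|_{L^p(w)}}{\sigma(Q)^{1/p}},\qquad
\tau^*_{T,p}(t):=\sup\frac{\|\chi_QT^*(w\chi_Q)\|_{L^{p'}(\sigma)}}{w(Q)^{1/p'}},
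$$
where the suprema run over all cubes $Q$ and all regular $w$ with $[w]_{A_p}\le t$. Infinite values are allowed. For such functions we write $\phi\preceq\psi$ if $\phi(t)\le C\psi(Ct)$ for all $t\ge1$, with $C$ independent of $T$, and $\phi\asymp\psi$ if $\phi\preceq\psi\preceq\phi$. Our first result is a testing theorem that has no hypothesis on a kernel.

\begin{thm}\label{thm:Testing}
If $p\in(1,\infty)$ and $T$ is a bounded linear operator on $L^2(\R^n)$, then
$$
\varphi_{T,p}\asymp\tau^*_{T,p}\qquad\text{and}\qquad \Phi_{T,p}\asymp\tau_{T,p}+\tau^*_{T,p}.
$$
The constants depend only on $n$ and $p$.
\end{thm}

\noindent Characterizations of this form go back to Sawyer's theorems for fractional integrals \cite{S1,S2}. The closest earlier result that we know is due to P\'erez, Treil, and Volberg \cite{PTV}. They proved that the $L^2(w)$ norm of a Calder\'on--Zygmund operator is controlled by $[w]_{A_2}$ and the two testing constants, hence by $[w]_{A_2}$ and the weak-type norms of $T$ and $T^*$. This was the starting point of the proof of the $A_2$ theorem in \cite{H}. Those theorems treat one weight, or one pair of weights, at a time, and they need positivity or smoothness of the kernel. We use instead the freedom to change the weight. Where a kernel estimate would allow a concentrated function to be replaced by its average, we build the concentration into a new weight of comparable characteristic.

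For a general operator, the usual passage from weak to strong type is by interpolation, as in \cite{B}, and it costs a power of $[w]_{A_p}$. Theorem \ref{thm:Testing} removes this loss.

\begin{cor}\label{cor:WeakStrong}
Let $p\in(1,\infty)$ and let $T$ be a bounded linear operator on $L^2(\R^n)$.
\begin{enumerate}
\item We have $\Phi_{T,p}(t)\asymp\varphi_{T,p}(t)+\varphi_{T^*,p'}(t^{p'-1})$.
\item If $T$ commutes with translations, then $\Phi_{T,2}\asymp\varphi_{T,2}$.
\item If $\psi$ is nondecreasing and both $T$ and $T^*$ map $L^1(v)$ to $L^{1,\infty}(v)$ with norm at most $\psi([v]_{A_1})$ for all $v\in A_1$, then $\Phi_{T,p}(t)\preceq\psi(t^\gamma)$.
\end{enumerate}
\end{cor}

We next turn to commutators. Put
$$
\varphi^{(k)}_{T,p}:=\sup_{\|b\|_{\BMO}\le1}\varphi_{T_b^k,p}\qquad\text{and}\qquad \Phi^{(k)}_{T,p}:=\sup_{\|b\|_{\BMO}\le1}\Phi_{T_b^k,p}.
$$

\begin{thm}\label{thm:Commutator}
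Let $p\in(1,\infty)$ and $k\ge1$. There is $C=C(n,p,k)$ with the following property. If $T$ is a bounded linear operator on $L^2(\R^n)$ that is not a multiplication operator, then for all sufficiently large $t$,
\begin{align*}
C^{-1}t^{k\gamma}\varphi_{T,p}(t/C)&\le\varphi^{(k)}_{T,p}(t)\le Ct^{k\gamma}\varphi_{T,p}(Ct),\\
C^{-1}t^{k\gamma}\Phi_{T,p}(t/C)&\le\Phi^{(k)}_{T,p}(t)\le Ct^{k\gamma}\Phi_{T,p}(Ct).
\end{align*}
The upper bounds hold for all $t\ge1$.
\end{thm}

\noindent The strong-type upper bound is the theorem of \cite{CPP}, proved by the conjugation method of \cite{CRW}. Theorem \ref{thm:Commutator} says that it is sharp for every operator with a nonzero commutator. Conjugation does not apply directly in the weak type, because a factor $e^{zb}$ cannot be moved into the measure of $L^{p,\infty}(w)$. It does apply to testing conditions, and so the weak-type upper bound comes from Theorem \ref{thm:Testing}. For the lower bounds we take from \cite{MRS} the idea of attaching small power singularities to a weight and placing localized logarithms on them. There the underlying weight is a power weight and the kernel is estimated from below. Here the weight is arbitrary, and weak convergence replaces the kernel estimate.

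Since $\varphi_{H,p}(t)\approx t$ (see \cite{HLMORSU} and \cite[Remark 1.5]{MRS}), we obtain
$$
\varphi^{(k)}_{H,p}(t)\approx t^{1+k\gamma}
$$
for large $t$. The case $k=1$ gives the exponent of \cite{PR,MRS}. A single symbol suffices for all $t$; see Remark \ref{rem:OneSymbol}. The results also apply to operators outside the Calder\'on--Zygmund class, such as the rough singular integrals of \cite{HRT} and the Marcinkiewicz multipliers of \cite{L}. If a nonconstant Fourier multiplier has optimal $A_2$ exponent $a$, then its optimal weak-type exponent is also $a$, and the optimal exponent for its commutators of order $k$ is $a+k$ in both senses.

The lower bound construction works for matrix weights too. The sharp matrix $A_2$ exponent of $H$ is $\frac32$ by \cite{NPTV,DPTV}, and we deduce the exponent for commutators.

\begin{thm}\label{thm:Matrix}
If $k\ge1$, then for all sufficiently large $t$,
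$$
\sup\|H_b^k\|_{L^2(W)\to L^2(W)}\approx t^{k+\frac32},
$$
where the supremum runs over real scalar symbols with $\|b\|_{\BMO}\le1$ and $2\times2$ matrix weights with $[W]_{A_2}\le t$.
\end{thm}

\noindent The point here is the lower bound; the upper bound is the usual conjugation argument.

\begin{rem}
Theorem \ref{thm:Testing} concerns classes of weights, and it is false for an individual weight. If $e_j(x)=e^{ijx}\chi_{[0,1]}(x)$, then $f\mapsto e_j\int fe_j$ has norm $1$ on $L^2(\R)$, while its unweighted testing constants are $O(j^{-1/2})$. Since $[w]_{A_2}=1$ only for constant weights, the dilation of $t$ in the relation $\asymp$ cannot be dropped.
\end{rem}

Section \ref{sec:Prelim} fixes notation and records two elementary lemmas. Section \ref{sec:Testing} contains the proofs of Theorem \ref{thm:Testing} and Corollary \ref{cor:WeakStrong}. Theorems \ref{thm:Commutator} and \ref{thm:Matrix} are proved in Section \ref{sec:Comm}.

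\section{Preliminaries}\label{sec:Prelim}

The letter $C$ and the constants implicit in $\lesssim$ and $\approx$ depend only on $n$, $p$, and $k$. We use the maximum norm $|x|$ on $\R^n$. Cubes are closed, with sides parallel to the axes. We write $Q(x,s)$ for the cube with center $x$ and side length $s$, $\ell(Q)$ for the side length of $Q$, $KQ$ for its concentric dilate, and $\langle f\rangle_Q$ for the average of $f$ on $Q$. If $Q\subseteq R$ and $K\ge1$, then $KQ\subseteq KR$.

The pairing $\langle f,g\rangle=\int fg$ is bilinear, $T^*$ is the corresponding adjoint, and $\|T\|$ is the norm on $L^2(\R^n)$. Weighted operator norms are computed on the space $L_c^\infty$ of bounded functions with compact support. For $f\in L^\infty_c$ and $b\in\BMO(\R^n)$, the John--Nirenberg theorem shows that
\begin{equation}\label{eq:Binomial}
T_b^kf=\sum_{j=0}^k(-1)^j\binom kjb^{k-j}T(b^jf)
\end{equation}
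is well defined.

The characteristic of a weight is $[w]_{A_p}:=\sup_Q\langle w\rangle_Q\langle\sigma\rangle_Q^{p-1}$. Since $[\sigma]_{A_{p'}}=[w]_{A_p}^{p'-1}$, we have
\begin{equation}\label{eq:Dual}
\tau^*_{T,p}(t)=\tau_{T^*,p'}(t^{p'-1}).
\end{equation}
We often use the identities $\|\sigma F\|_{L^p(w)}=\|F\|_{L^p(\sigma)}$ and $\|wG\|_{L^{p'}(\sigma)}=\|G\|_{L^{p'}(w)}$.

For a constant $c>0$, one has $[\max(w,c)]_{A_p}\le2[w]_{A_p}$, and dually $[\min(w,c)]_{A_p}\le2^{p-1}[w]_{A_p}$. By Fatou's lemma and dominated convergence, it is therefore enough to prove upper bounds for regular weights.

\begin{lemma}\label{lem:Multiples}
Let $w$ be regular with $[w]_{A_p}\le t$. If $|f|\le\sigma\chi_Q$ and $g$ is bounded and supported in $Q$, then
$$
|\langle Tf,g\rangle|\lesssim\tau_{T,p}(Ct)\,\sigma(Q)^{1/p}\|g\|_{L^{p'}(\sigma)}.
$$
\end{lemma}

\begin{proof}
We may assume that $f$ is real. The function $\sigma_1=2\sigma+f$ satisfies $\sigma\le\sigma_1\le3\sigma$, so $w_1=\sigma_1^{1-p}$ is regular, comparable to $w$, and $[w_1]_{A_p}\le3^{p-1}t$. Write $f=\sigma_1\chi_Q-2\sigma\chi_Q$, test with $w_1$ and $w$, and apply H\"older's inequality.
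\end{proof}

\begin{lemma}\label{lem:Exp}
There is $c=c(n,p)>0$ such that if $[w]_{A_p}\le t$, $\|b\|_{\BMO}\le1$, and $\nu\in\{w,\sigma\}$, then for every cube $Q$,
$$
\int_Q\exp\big(ct^{-\gamma}|b-\langle b\rangle_Q|\big)\,\nu\lesssim\nu(Q).
$$
\end{lemma}

\begin{proof}
The sharp reverse H\"older inequality \cite{HP} gives $r>1$ with $r'\lesssim t^\gamma$ and $\langle\nu^r\rangle_Q^{1/r}\le2\langle\nu\rangle_Q$. Combine H\"older's inequality with the John--Nirenberg theorem.
\end{proof}

\section{The testing theorem}\label{sec:Testing}

In Subsections \ref{sub:Max}--\ref{sub:Stop} we fix a regular weight $w$ with $[w]_{A_p}\le t$, and abbreviate $\tau=\tau_{T,p}$ and $\tau^*=\tau^*_{T,p}$. Set $m=\max(p,p')$ and $q=\frac12(1+\min(p,p'))$.

\subsection{Maximal functions}\label{sub:Max}

The doubling constants of $w$ and $\sigma$ depend on $t$, so we replace these measures by set functions that double uniformly. For $\nu\in\{w,\sigma\}$ and $h\in L_c^\infty$, let
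\begin{gather*}
\nu^*(Q):=\sup_{R\supseteq Q}\Big(\frac{|Q|}{|R|}\Big)^m\nu(R),\qquad
[h]_{\nu,Q}:=\Big(\frac1{\nu^*(Q)}\int_Q|h|^q\nu\Big)^{1/q},\\
M_\nu h(x):=\sup_{Q\ni x}\,[h]_{\nu,Q},
\end{gather*}
where $R$ and $Q$ range over cubes. For $K\ge1$, the definitions give
\begin{equation}\label{eq:Doubling}
\nu(Q)\le\nu^*(Q),\qquad\nu^*(KQ)\le K^{nm}\nu^*(Q),\qquad[h]_{\nu,Q}\le K^{nm/q}[h]_{\nu,KQ}.
\end{equation}
Part (3) of the next lemma is a version of the Coifman--Rochberg lemma \cite{CR}.

\begin{lemma}\label{lem:Max}
Let $\nu\in\{w,\sigma\}$, let $h\in L^\infty_c$, and let $Q$ be a cube. Then:
\begin{enumerate}
\item $w^*(Q)\sigma^*(Q)^{p-1}\lesssim t|Q|^p$;
\item $|h|\le M_\nu h\le\|h\|_\infty$ almost everywhere, and $M_\nu$ is bounded on $L^r(\nu)$ for $r>q$, with norm depending only on $n$, $p$, and $r$;
\item $\int_QM_\nu h\,\nu\lesssim\nu^*(Q)\inf_QM_\nu h$.
\end{enumerate}
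\end{lemma}

\begin{proof}
(1) Let $R_1,R_2\supseteq Q$, and let $R$ be the larger of these cubes. Then $3R$ contains both. Since $m\ge p$ and $m(p-1)\ge p$,
$$
\Big(\frac{|Q|}{|R_1|}\Big)^mw(R_1)\Big[\Big(\frac{|Q|}{|R_2|}\Big)^m\sigma(R_2)\Big]^{p-1}
\le\Big(\frac{|Q|}{|R|}\Big)^pw(3R)\sigma(3R)^{p-1}\le3^{np}t|Q|^p.
$$

(2) The upper pointwise bound is clear. We have $\nu^*(Q)/|Q|=\sup_{R\supseteq Q}(|Q|/|R|)^{m-1}\langle\nu\rangle_R$. As $\nu$ is bounded and $m>1$, this tends to $\nu(x)$ when $Q$ shrinks to a Lebesgue point $x$ of $\nu$. The lower pointwise bound follows by Lebesgue differentiation. Since $\nu(3R)\lesssim\nu^*(R)$, the Vitali covering lemma gives
\begin{equation}\label{eq:Weakq}
\nu(\{M_\nu h>\lambda\})\lesssim\lambda^{-q}\int|h|^q\nu,
\end{equation}
and interpolation gives the $L^r(\nu)$ bound.

(3) A cube $R$ that meets $Q$ satisfies $R\subseteq3Q$ or $Q\subseteq3R$. Thus \eqref{eq:Doubling} gives
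$$
M_\nu h\le M_\nu(h\chi_{3Q})+C\inf_QM_\nu h\quad\text{on }Q.
$$
By \eqref{eq:Weakq} and Kolmogorov's inequality,
\begin{equation*}
\int_QM_\nu(h\chi_{3Q})\,\nu\lesssim\nu(Q)^{1-\frac1q}\nu^*(3Q)^{\frac1q}[h]_{\nu,3Q}\lesssim\nu^*(Q)\inf_QM_\nu h.\qedhere
\end{equation*}
\end{proof}

Now fix nonzero $F,G\in L_c^\infty$. Our aim is to estimate $\langle T(\sigma F),wG\rangle$. Define the positive numbers
$$
\alpha(Q):=\sup_{R\supseteq Q}[F]_{\sigma,R}\qquad\text{and}\qquad\beta(Q):=\sup_{R\supseteq Q}[G]_{w,R}.
$$
By \eqref{eq:Doubling}, for $K\ge1$,
\begin{equation}\label{eq:Slow}
Q'\subseteq KQ\quad\Longrightarrow\quad\alpha(Q)\le K^{nm/q}\alpha(Q').
\end{equation}
In particular, $\alpha(Q(x,s))$ is continuous in $(x,s)$ and nonincreasing in $s$. Also, $\alpha(Q)\le M_\sigma F$ on $Q$. The same holds for $\beta$ and $M_wG$.

\subsection{Changing the weight}

The next lemma takes the place of kernel estimates.

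\begin{lemma}\label{lem:Local}
Let $\cA$ and $\cB$ be finite families of nonoverlapping cubes contained in a cube $Q$, with unions $A$ and $B$. Suppose that
\begin{equation}\label{eq:Separated}
\dist(P,P')\ge\tfrac12\max(\ell(P),\ell(P'))
\end{equation}
for all $P\in\cA$ and $P'\in\cB$. Let $\lambda>0$ satisfy $\lambda\ge\alpha(P)$ for all $P\in\cA$. If $|F'|\le|F|\chi_A$ and $|G'|\le|G|\chi_B$, then
$$
|\langle T(\sigma F'),wG'\rangle|\lesssim\tau(Ct)\Big(\lambda^{p-1}\int_Q(\lambda+M_\sigma F)\sigma\Big)^{\frac1p}\Big(\sum_{P\in\cB}\beta(P)^{p'-1}\int_P|G|w\Big)^{\frac1{p'}}.
$$
\end{lemma}

\begin{proof}
Set
$$
h_1=\frac{F\chi_A}\lambda,\qquad h_2=\sum_{P\in\cB}\frac{G\chi_P}{\beta(P)},\qquad u=1+M_\sigma h_1,\qquad v=1+M_wh_2.
$$
We first show that
\begin{equation}\label{eq:uv}
v\lesssim1\text{ on }A\qquad\text{and}\qquad u\lesssim1\text{ on }B.
\end{equation}
Let $R$ be a cube that meets $A$. By \eqref{eq:Separated}, each $P\in\cB$ that meets $R$ has $\ell(P)\le2\ell(R)$. Hence $P\subseteq5R$ and $\beta(P)\ge[G]_{w,5R}$. If $G$ does not vanish almost everywhere on $5R$, it follows that
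$$
\int_R|h_2|^qw\le[G]_{w,5R}^{-q}\int_{5R}|G|^qw=w^*(5R)\lesssim w^*(R),
$$
and otherwise the left-hand side is zero. This proves the bound for $v$. The bound for $u$ is proved in the same way, using $\lambda\ge\alpha(P)$.

Consider the regular weight $\widetilde w=wvu^{1-p}$, whose dual weight is $\widetilde\sigma=\sigma uv^{1-p'}$. For any cube $R$, Lemma \ref{lem:Max}(3) gives
$$
\widetilde w(R)\lesssim w^*(R)\big(\inf_Rv\big)\big(\inf_Ru\big)^{1-p},\qquad
\widetilde\sigma(R)\lesssim\sigma^*(R)\big(\inf_Ru\big)\big(\inf_Rv\big)^{1-p'}.
$$
The infima cancel in $\widetilde w(R)\widetilde\sigma(R)^{p-1}$, so $[\widetilde w]_{A_p}\lesssim t$ by Lemma \ref{lem:Max}(1).

On $A$ we have $|F|\le\lambda u$, so \eqref{eq:uv} gives $|\sigma F'|\lesssim\lambda\widetilde\sigma\chi_Q$. Since $v\ge1$,
$$
\lambda^p\widetilde\sigma(Q)\le\lambda^{p}\int_Qu\sigma\le\lambda^{p-1}\int_Q(\lambda+M_\sigma F)\sigma.
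$$
On $P\in\cB$ we have $|G|\le\beta(P)v$, so \eqref{eq:uv} gives
$$
|wG'|^{p'}\widetilde\sigma\lesssim|G|^{p'}v^{1-p'}w\le\beta(P)^{p'-1}|G|w.
$$
Now apply Lemma \ref{lem:Multiples} with the weight $\widetilde w$.
\end{proof}

\subsection{Scale functions}

To produce the separation \eqref{eq:Separated}, we use stopping times that are Lipschitz functions of the position, as in the work of David and Semmes \cite{DS}. Fix $N\in\mathbb N$ such that $F$ and $G$ are supported in $[-2^N,2^N]^n$. A \emph{scale function} is a $\frac1{10}$-Lipschitz function $\rho\colon\R^n\to[2^{-N},2^N]$. Put
$$
\alpha_\rho(x):=\alpha(Q(x,\rho(x)))\qquad\text{and}\qquad\beta_\rho(x):=\beta(Q(x,\rho(x))).
$$
These functions increase when $\rho$ decreases, and they are bounded by $M_\sigma F$ and $M_wG$, respectively.

\begin{lemma}\label{lem:Refine}
For each scale function $\rho$ there is a scale function $\rho'\le\rho$ such that $\alpha_{\rho'}\lesssim\alpha_\rho$ everywhere and $\alpha_{\rho'}\ge2\alpha_\rho$ on $\{\rho'>2^{-N}\}$. The same statement holds for $\beta$.
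\end{lemma}

\begin{proof}
Let $r(x)$ be the least $s\ge2^{-N}$ with $\alpha(Q(x,s))\le2\alpha_\rho(x)$, and set
$$
\rho'(x)=\inf_{y}\big(r(y)+\tfrac1{10}|x-y|\big).
$$
This is a scale function with $\rho'\le r\le\rho$. If $\rho'(x)>2^{-N}$, then $r(x)>2^{-N}$, and continuity gives $2\alpha_\rho(x)=\alpha(Q(x,r(x)))\le\alpha_{\rho'}(x)$.

If $\rho'(x)\ge\rho(x)/4$, the upper bound follows from \eqref{eq:Slow}. Otherwise, choose $y$ with $r(y)+\frac1{10}|x-y|<2\rho'(x)$. Then $|x-y|<5\rho(x)$, so $\rho(y)\ge\rho(x)/2$. Therefore
$$
Q(y,r(y))\subseteq42\,Q(x,\rho'(x))\qquad\text{and}\qquad Q(x,\rho(x))\subseteq22\,Q(y,\rho(y)).
$$
Two applications of \eqref{eq:Slow} give $\alpha_{\rho'}(x)\lesssim\alpha(Q(y,r(y)))\le2\alpha_\rho(y)\lesssim\alpha_\rho(x)$.
\end{proof}

Let $\cP(\rho)$ be the family of maximal dyadic cubes $P$ with $\ell(P)\le\min_P\rho$. These cubes tile $\R^n$, and $\cP(\rho')$ refines $\cP(\rho)$ when $\rho'\le\rho$. The parent of $P\in\cP(\rho)$ lies in $3P$ and contains a point where $\rho<2\ell(P)$. Hence
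\begin{equation}\label{eq:Whitney}
0.9\,\ell(P)\le\rho\le2.3\,\ell(P)\quad\text{on }3P.
\end{equation}
This has two consequences.
\begin{itemize}
\item[(P1)] The cubes $3P$, $P\in\cP(\rho)$, have bounded overlap. By \eqref{eq:Slow}, $\alpha_\rho\approx\alpha(P)$ and $\beta_\rho\approx\beta(P)$ on $3P$.
\item[(P2)] If two cubes of $\cP(\rho)$ meet, their side lengths differ by a factor of at most $2$. So the cubes that meet $P$ cover $2P$, there are at most $4^n$ of them, and any two disjoint cubes of $\cP(\rho)$ satisfy \eqref{eq:Separated}.
\end{itemize}
The part of the pairing that lies below the scale $\rho$ is the finite sum
$$
D(\rho):=\sum_{\substack{P,P'\in\cP(\rho)\\P\cap P'\ne\varnothing}}\langle T(\sigma F\chi_P),wG\chi_{P'}\rangle.
$$

\begin{prop}\label{prop:Step}
Let $\rho'\le\rho$ be scale functions with $\alpha_{\rho'}\lesssim\alpha_\rho$, let $E=\{\rho>2^{-N}\}$, and let $0\le\theta\le p$. Then
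$$
|D(\rho)-D(\rho')|\lesssim\tau(Ct)\Big(\int_E\alpha_{\rho'}^{p-1-\theta}M_\sigma F\,\sigma\Big)^{\frac1p}\Big(\int_E\alpha_{\rho'}^{\theta(p'-1)}\beta_{\rho'}^{p'-1}M_wG\,w\Big)^{\frac1{p'}}.
$$
If instead $\beta_{\rho'}\lesssim\beta_\rho$, then the estimate with $\theta=0$ holds with $\tau^*$ in place of $\tau$.
\end{prop}

\begin{proof}
The difference $D(\rho)-D(\rho')$ is the sum, over the pairs $S,S'\in\cP(\rho)$ with $S\cap S'\ne\varnothing$, of
$$
I(S,S'):=\sum_{\substack{P,P'\in\cP(\rho'),\ P\cap P'=\varnothing\\P\subseteq S,\ P'\subseteq S'}}\langle T(\sigma F\chi_P),wG\chi_{P'}\rangle.
$$
This sum is empty if $\ell(S)=\ell(S')=2^{-N}$. For any other pair, let $Q$ be the triple of the larger of $S$ and $S'$, choosing $S$ in case of a tie. Then $S\cup S'\subseteq Q$, and $Q\subseteq E$ by \eqref{eq:Whitney}. By (P1) and (P2), the cubes $Q$ arising from all the pairs have bounded overlap.

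Fix one pair. By (P1) and the hypothesis, there is $\lambda>0$ such that
\begin{equation}\label{eq:Lambda}
\lambda\approx\alpha_\rho\approx\alpha_{\rho'}\le M_\sigma F\quad\text{on }Q,
\end{equation}
and such that $\lambda\ge\alpha(P)$ for all $P\in\cP(\rho')$ contained in $S$.

We now decouple the sum. Form a random family $\cB$ by including each $P'\in\cP(\rho')$ with $P'\subseteq S'$ independently with probability $\frac12$. Let $\cA$ consist of the cubes $P\in\cP(\rho')$ with $P\subseteq S$ that meet no cube of $\cB$. Let $d(P)\le4^n$ be the number of cubes of $\cP(\rho')$ that lie in $S'$ and meet $P$. For $P\subseteq S$ and $P'\subseteq S'$, the event $\{P\in\cA,\ P'\in\cB\}$ has probability $2^{-1-d(P)}$ if $P\cap P'=\varnothing$, and probability zero otherwise. Thus
$$
I(S,S')=\mathbb E\,\Big\langle T\Big(\sigma\sum_{P\in\cA}2^{1+d(P)}F\chi_P\Big),\ w\sum_{P'\in\cB}G\chi_{P'}\Big\rangle.
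$$
By (P2), Lemma \ref{lem:Local} applies to each outcome. Using \eqref{eq:Lambda}, (P1) for $\rho'$, and $|G|\le M_wG$, we obtain
$$
|I(S,S')|\lesssim\tau(Ct)\Big(\int_Q\alpha_{\rho'}^{p-1}M_\sigma F\,\sigma\Big)^{\frac1p}\Big(\int_Q\beta_{\rho'}^{p'-1}M_wG\,w\Big)^{\frac1{p'}}.
$$
Multiply the first integral by $\lambda^{-\theta}$ and the second by $\lambda^{\theta(p'-1)}$, which leaves the product unchanged. Then use \eqref{eq:Lambda} and sum over the pairs by H\"older's inequality.

The last statement follows by exchanging $(T,p,w,F)$ with $(T^*,p',\sigma,G)$ and using \eqref{eq:Dual}. The numbers $m$ and $q$ and the sums $D(\rho)$ are unchanged by this exchange.
\end{proof}

\subsection{An alternating stopping time}\label{sub:Stop}

We next sum the estimates of Proposition \ref{prop:Step}. For the strong type, we stop alternately for $F$ and for $G$, so that the averages of both functions grow geometrically along one sequence of scales.

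\begin{prop}\label{prop:Main}
If $w$ is regular with $[w]_{A_p}\le t$ and $F\in L^\infty_c$, then
\begin{equation}\label{eq:Strong}
\|T(\sigma F)\|_{L^p(w)}\lesssim\big(\tau(Ct)+\tau^*(Ct)\big)\|F\|_{L^p(\sigma)}.
\end{equation}
If also $|F|\le1$, then
\begin{equation}\label{eq:Restricted}
\|T(\sigma F)\|_{L^p(w)}\lesssim\tau(Ct)\|F\|_{L^1(\sigma)}^{1/p}.
\end{equation}
\end{prop}

\begin{proof}
By duality, it suffices to estimate $\langle T(\sigma F),wG\rangle$ for $G\in L_c^\infty$ with $\|G\|_{L^{p'}(w)}=1$. Since $T$ is bounded on $L^2$ and $w$ is regular, we may mollify and assume that $F$ is continuous and nonzero.

For the constant scale function $2^N$, every cube that contributes contains the origin. Hence $D(2^N)=\langle T(\sigma F),wG\rangle$. At the other extreme, Lemma \ref{lem:Multiples} gives
\begin{align*}
|D(2^{-N})|&\le\sum_{P\in\cP(2^{-N})}|\langle T(\sigma F\chi_P),wG\chi_{3P}\rangle|\\
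&\lesssim\tau(Ct)\Big(\sum_{P\in\cP(2^{-N})}\|F\|_{L^\infty(P)}^p\sigma(3P)\Big)^{\frac1p}.
\end{align*}
The last sum tends to $3^n\|F\|_{L^p(\sigma)}^p$ as $N\to\infty$. We fix $N$ so large that
\begin{equation}\label{eq:Bottom}
|D(2^{-N})|\lesssim\tau(Ct)\|F\|_{L^p(\sigma)}.
\end{equation}

Let $\rho_0=2^N$. Obtain $\rho_{j+1}$ from $\rho_j$ by Lemma \ref{lem:Refine}, applied to $\alpha$ when $j$ is even and to $\beta$ when $j$ is odd. Write $\alpha_j=\alpha_{\rho_j}$, $\beta_j=\beta_{\rho_j}$, and $E_j=\{\rho_j>2^{-N}\}$. The sets $E_j$ decrease, the sequences $\alpha_j$ and $\beta_j$ are nondecreasing, and
$$
\alpha_{j+2}\ge2\alpha_j\quad\text{and}\quad\beta_{j+2}\ge2\beta_j\quad\text{on }E_{j+2}.
$$
By \eqref{eq:Slow}, $\alpha_j\le2^{2Nnm/q}\alpha_0$. So $E_j$ is empty, that is, $\rho_j\equiv2^{-N}$, for large $j$. At each point, the terms $\chi_{E_j}\alpha_{j+1}$ that are nonzero form a sequence that doubles every two steps, apart possibly from its last term, and all of them are at most $M_\sigma F$. Thus, for $\kappa>0$,
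\begin{equation}\label{eq:Geometric}
\sum_j\chi_{E_j}\alpha_{j+1}^\kappa\le C_\kappa(M_\sigma F)^\kappa,
\end{equation}
and likewise for $\beta_j$ and $M_wG$. Proposition \ref{prop:Step} with $\theta=0$, H\"older's inequality in $j$, and \eqref{eq:Geometric} give
$$
\sum_j|D(\rho_j)-D(\rho_{j+1})|\lesssim\big(\tau(Ct)+\tau^*(Ct)\big)\|M_\sigma F\|_{L^p(\sigma)}\|M_wG\|_{L^{p'}(w)}.
$$
Since $q<\min(p,p')$, Lemma \ref{lem:Max}(2) and \eqref{eq:Bottom} prove \eqref{eq:Strong}.

Suppose now that $|F|\le1$. This time apply Lemma \ref{lem:Refine} to $\alpha$ at every step. The process again terminates and \eqref{eq:Geometric} holds, while for $\beta_j$ we use only $\beta_j\le M_wG$. Take $\theta=(p-q)/2$, so that $p-\theta>q>1$. Proposition \ref{prop:Step} and H\"older's inequality give
\begin{align*}
\sum_j&|D(\rho_j)-D(\rho_{j+1})|\\
&\lesssim\tau(Ct)\Big(\int(M_\sigma F)^{p-\theta}\sigma\Big)^{\frac1p}\Big(\int(M_\sigma F)^{\theta(p'-1)}(M_wG)^{p'}w\Big)^{\frac1{p'}}.
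\end{align*}
The last integral is $\lesssim1$, because $M_\sigma F\le1$. The first is $\lesssim\int|F|^{p-\theta}\sigma\le\|F\|_{L^1(\sigma)}$. Together with \eqref{eq:Bottom} and $|F|^p\le|F|$, this proves \eqref{eq:Restricted}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:Testing} and Corollary \ref{cor:WeakStrong}}

\begin{proof}[Proof of Theorem \ref{thm:Testing}]
By duality, $\max(\tau_{T,p},\tau_{T,p}^*)\le\Phi_{T,p}$. For $f\in L^\infty_c$, Kolmogorov's inequality gives
$$
|\langle f,T^*(w\chi_Q)\rangle|\le\int_Q|Tf|w\le p'\|Tf\|_{L^{p,\infty}(w)}w(Q)^{1/p'},
$$
so $\tau^*_{T,p}\le p'\varphi_{T,p}$.

For the reverse inequalities we may assume that $w$ is regular, and then \eqref{eq:Strong} is the strong-type bound. For the weak type, let $f\in L_c^\infty$ and let $U$ be a bounded measurable subset of $\{|Tf|>\lambda\}$. Choose $G$ with $|G|=\chi_U$ and $G\,Tf=|Tf|\chi_U$. By \eqref{eq:Restricted} for $T^*$, $p'$, and $\sigma$, and by \eqref{eq:Dual},
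$$
\lambda w(U)\le\langle f,T^*(wG)\rangle\lesssim\tau^*_{T,p}(Ct)\|f\|_{L^p(w)}w(U)^{1/p'}.
$$
Divide by $w(U)^{1/p'}$ and take the supremum over $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:WeakStrong}]
Part (1) follows from Theorem \ref{thm:Testing} and $\tau_{T,p}(t)=\tau^*_{T^*,p'}(t^{p'-1})$. If $T$ commutes with translations, then $T^*$ is the conjugate of $T$ by the reflection $x\mapsto-x$. This reflection preserves $[w]_{A_2}$, so (2) follows from (1).

For (3), we recall an argument of Lerner, Ombrosi, and P\'erez \cite{LOP}. Let $[w]_{A_p}\le t$, and let $f$ and $U$ be as in the preceding proof, with $|U|>0$. By \cite{B}, the Hardy--Littlewood maximal operator has norm $\lesssim t$ on $L^{p'}(\sigma)$. Rubio de Francia's iteration therefore gives $v\ge w\chi_U$ with $[v]_{A_1}\lesssim t$ and $\|v\|_{L^{p'}(\sigma)}\le2w(U)^{1/p'}$. Hence
$$
\lambda w(U)\le\psi(Ct)\int|f|v\le2\psi(Ct)\|f\|_{L^p(w)}w(U)^{1/p'}.
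$$
Thus $\varphi_{T,p}\preceq\psi$. Similarly $\varphi_{T^*,p'}\preceq\psi$, and (1) applies.
\end{proof}

\section{Proofs of the commutator bounds}\label{sec:Comm}

By Theorem \ref{thm:Testing}, it is enough to compare the testing bounds of $T$ and $T_b^k$. When $b$ is bounded, $T_b^k$ is bounded on $L^2$ and $(T_b^k)^*=(-1)^k(T^*)_b^k$.

\subsection{The upper bound}

\begin{prop}\label{prop:Upper}
If $b$ is real and bounded and $\|b\|_{\BMO}\le1$, then
$$
\tau_{T_b^k,p}(t)\lesssim t^{k\gamma}\tau_{T,p}(Ct).
$$
\end{prop}

\begin{proof}
Fix a cube $Q$ and a regular $w$ with $[w]_{A_p}\le t$. Subtracting a constant, assume that $\langle b\rangle_Q=0$. Let $K=2p'+p$ and $\varepsilon=cK^{-1}t^{-\gamma}$, with $c$ as in Lemma \ref{lem:Exp}. By Cauchy's formula,
\begin{equation}\label{eq:Cauchy}
T_b^kf=\frac{k!}{2\pi i}\int_{|z|=\varepsilon}e^{zb}T(e^{-zb}f)\,\frac{dz}{z^{k+1}}.
\end{equation}
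Fix $|z|=\varepsilon$ and put $s=\operatorname{Re}z$. The weight $w_s=we^{psb}$ is regular, and its dual weight is $\sigma_s=\sigma e^{-p'sb}$. Lemma \ref{lem:Exp} shows that $[w_s]_{A_p}\lesssim t$.

Write $e^{-zb}\sigma\chi_Q=\sigma_sF$, and let $U_j=\{x\in Q\colon j\le\varepsilon|b(x)|<j+1\}$ for $j\ge0$. On $U_j$ we have $|F|=e^{(p'-1)sb}\lesssim e^{(p'-1)j}$. By Lemma \ref{lem:Exp} and Chebyshev's inequality,
$$
\sigma_s(U_j)\lesssim e^{p'j}\sigma(U_j)\lesssim e^{(p'-K)j}\sigma(Q).
$$
Apply \eqref{eq:Restricted}, with the weight $w_s$, to a normalized multiple of each $F\chi_{U_j}$. Since $p'-1+(p'-K)/p=-1$, we get
$$
\|e^{zb}T(e^{-zb}\sigma\chi_Q)\|_{L^p(w)}=\|T(\sigma_sF)\|_{L^p(w_s)}\lesssim\tau_{T,p}(Ct)\,\sigma(Q)^{1/p}\sum_{j\ge0}e^{-j}.
$$
Inserting this in \eqref{eq:Cauchy} produces the factor $\varepsilon^{-k}\approx t^{k\gamma}$.
\end{proof}

\subsection{The lower bound}

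Let $\mathcal S$ be the class of real symbols $b\in L^\infty_c$ with $\|b\|_{\BMO}\le1$.

\begin{prop}\label{prop:Lower}
For all $t\ge1$,
$$
\tau_{T,p}(t)\le\|T\|+Ct^{-k\gamma}\sup_{b\in\mathcal S}\tau_{T_b^k,p}(Ct).
$$
\end{prop}

\begin{proof}
Fix a cube $Q$, a regular $w$ with $[w]_{A_p}\le t$, and a bounded $g$ supported in $Q$ with $\|g\|_{L^{p'}(\sigma)}=1$. We must bound $X:=|\langle T(\sigma\chi_Q),g\rangle|$.

\smallskip\noindent\textbf{Step 1: Reduction to step functions.}
Tile $\R^n$ by a grid of cubes of side $\delta=2^{-j}\ell(Q)$ that also tiles $Q$. Let $\mathbb E_\delta$ denote averaging over these cubes. Put $\sigma_\delta=\mathbb E_\delta\sigma$ and $w_\delta=\sigma_\delta^{1-p}$, so that $w_\delta\le\mathbb E_\delta w$ by Jensen's inequality. Given a cube $R$, let $R'$ be the concentric cube of side $3\max(\ell(R),\delta)$. It contains all grid cubes that meet $R$, and therefore
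$$
\langle\sigma_\delta\rangle_R\le3^n\langle\sigma\rangle_{R'}\qquad\text{and}\qquad\langle w_\delta\rangle_R\le3^n\langle w\rangle_{R'}.
$$
Thus $[w_\delta]_{A_p}\lesssim t$; compare \cite[Lemma 3.1]{L}. As $\delta\to0$, we have $\sigma_\delta\to\sigma$ and $\mathbb E_\delta g\to g$ boundedly almost everywhere. We may therefore assume that $\sigma$ and $g$ are constant on the cubes of such a grid, and that $[w]_{A_p}\lesssim t$.

\smallskip\noindent\textbf{Step 2: Separation of the supports.}
Summing over the grid cubes $P\subseteq Q$, we have
$$
\sum_P|\langle T(\sigma\chi_P),g\chi_P\rangle|\le\|T\|\int_Q|g|\sigma\le\|T\|\sigma(Q)^{1/p}.
$$
Assign each $P$ independently, with equal probabilities, to one of two sets $A_1$ and $A_2$. The expectation of $Y:=\langle T(\sigma\chi_{A_1}),g\chi_{A_2}\rangle$ is one quarter of the off-diagonal sum. So we can fix $A_1$ and $A_2$ such that
\begin{equation}\label{eq:Off}
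X\le\|T\|\sigma(Q)^{1/p}+4|Y|.
\end{equation}

\smallskip\noindent\textbf{Step 3: Construction of the symbol and the weight.}
Let $L=t^\gamma$. Let $A=A_1$ if $p\le2$, and $A=A_2$ if $p>2$. Subdivide the grid cubes in $A$ into cubes $J$ of a small side length $\eta$. On a cube $J$ with center $c_J$, put $r(x)=2|x-c_J|/\eta\in[0,1]$ and
\begin{gather*}
b=\min\Big(L,\log\frac1r\Big),\qquad u=1+\frac1L\max(r,e^{-2L})^{\frac nL-n},\\
h=\frac1Lr^{\frac nL-n}\chi_{\{e^{-2L}\le r\le e^{-L}\}}.
\end{gather*}
Off $A$, put $b=h=0$ and $u=1$. With respect to normalized measure on $J$, the function $r$ has distribution $nr^{n-1}dr$. Hence
\begin{equation}\label{eq:Means}
\langle b\rangle_J\le1,\qquad\langle u\rangle_J\le2,\qquad\langle h\rangle_J=c_n:=e^{-n}-e^{-2n}.
\end{equation}
Moreover, $0\le h\le u$, and $b=L$ where $h\ne0$. Define a regular weight $\widetilde w$, with dual weight $\widetilde\sigma$, and two functions as follows:
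$$
\begin{array}{llll}
\widetilde\sigma=\sigma u,&\widetilde f=\sigma h,&\widetilde g=g\chi_{A_2}&\quad\text{if }p\le2,\\[2pt]
\widetilde w=wu,&\widetilde f=\sigma\chi_{A_1},&\widetilde g=gh&\quad\text{if }p>2.
\end{array}
$$

We claim that $\|b\|_{\BMO}\lesssim1$ and $[\widetilde w]_{A_p}\lesssim t$. There are three kinds of cubes $R$ to consider.
\begin{itemize}
\item If $\ell(R)\ge\eta/4$, then each $J$ that meets $R$ lies in $9R$. Since $w$ is constant on $J$ and $u\ge1$, \eqref{eq:Means} gives $\langle b\rangle_R\lesssim1$, $\langle\widetilde w\rangle_R\lesssim\langle w\rangle_{9R}$, and $\langle\widetilde\sigma\rangle_R\lesssim\langle\sigma\rangle_{9R}$.
\item If $R$ lies in one $J$, then $b$ is a truncated logarithm on $R$ and $w$ is constant on $R$. The power weight $|x|^{n/L-n}$ has $A_1$ characteristic $\lesssim L$, so $\langle u\rangle_R\lesssim L\inf_Ru$. Thus $\langle\widetilde w\rangle_R\langle\widetilde\sigma\rangle_R^{p-1}$ is $\lesssim L^{p-1}=t$ when $p\le2$, and is $\lesssim L=t$ when $p>2$.
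\item In the remaining case, $r\ge\frac12$ on $R\cap J$ for each $J$. So $0\le b\le\log2$ and $u\approx1$ on $R$.
\end{itemize}
This proves the claim.

\smallskip\noindent\textbf{Step 4: Passage to the limit.}
In both cases,
$$
|\widetilde f|\le\widetilde\sigma\chi_Q,\qquad\widetilde\sigma(Q)\le2\sigma(Q),\qquad\|\widetilde g\|_{L^{p'}(\widetilde\sigma)}\le1.
$$
For $p>2$, the last inequality uses $h^{p'}u^{1-p'}\le h$ and $\langle h\rangle_J\le1$. The symbol $b$ equals $L$ almost everywhere where one of $\widetilde f$ and $\widetilde g$ is nonzero, and it equals $0$ almost everywhere where the other is nonzero. So \eqref{eq:Binomial} and Lemma \ref{lem:Multiples} give
$$
L^k|\langle T\widetilde f,\widetilde g\rangle|=|\langle T_b^k\widetilde f,\widetilde g\rangle|\lesssim\sigma(Q)^{1/p}\sup_{b'\in\mathcal S}\tau_{T_{b'}^k,p}(Ct).
$$
Let $\eta\to0$ with $L$ fixed. The functions $h$ are uniformly bounded, and they converge weakly in $L^2$ to $c_n\chi_A$. Only one of $\widetilde f$ and $\widetilde g$ depends on $\eta$, so $\langle T\widetilde f,\widetilde g\rangle\to c_nY$. The proposition now follows from \eqref{eq:Off}.
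\end{proof}

\subsection{Proof of Theorem \ref{thm:Commutator}}

\begin{proof}[Proof of Theorem \ref{thm:Commutator}]
Since $(p'-1)\max(1,p-1)=\gamma$, identity \eqref{eq:Dual} shows that Propositions \ref{prop:Upper} and \ref{prop:Lower} also hold with $\tau^*$ in place of $\tau$.

For bounded $b$, the upper bounds follow from Proposition \ref{prop:Upper} and Theorem \ref{thm:Testing}, applied to both $T_b^k$ and $T$. For general $b$, the truncations $b_j=\max(-j,\min(b,j))$ satisfy $\|b_j\|_{\BMO}\le2\|b\|_{\BMO}$. By \eqref{eq:Binomial}, $T_{b_j}^kf\to T_b^kf$ almost everywhere along a subsequence, so Fatou's lemma applies.

In the other direction, Proposition \ref{prop:Lower} and Theorem \ref{thm:Testing} give
\begin{equation}\label{eq:Absorb}
\varphi_{T,p}(t)\le C\|T\|+Ct^{-k\gamma}\sup_{b\in\mathcal S}\varphi_{T_b^k,p}(Ct),
\end{equation}
and the same inequality for $\Phi$. Since $T$ is not a multiplication operator, it does not commute with all multiplications by indicator functions. Hence there are a measurable set $U$ and a function $f\in L^\infty_c$ vanishing on $U$ such that $\chi_UTf\ne0$. The weight equal to $t$ on $U$ and to $1$ elsewhere has characteristic at most $t$. It shows that
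$$
\Phi_{T,p}(t)\ge\varphi_{T,p}(t)\ge c_Tt^{1/p}
$$
for some $c_T>0$. For large $t$ we may therefore absorb $C\|T\|$ into the left-hand side of \eqref{eq:Absorb}, and the lower bounds follow.
\end{proof}

\begin{rem}\label{rem:OneSymbol}
If $T$ also commutes with translations and $\varphi_{T,p}$ is finite, then one symbol gives the weak-type lower bound for all large $t$. For each $t=2^j$, choose $b_j\in\mathcal S$, a weight $w_j$, a function $f_j$, and a cube $Q_j$ containing the supports of $b_j$ and $f_j$, such that $\chi_{Q_j}T_{b_j}^kf_j$ realizes the bound up to a constant factor. Translate these data successively so that the cubes $Q_j$ are disjoint, and so that any cube meeting both $Q_j$ and an earlier $Q_i$ has measure at least $j+\sum_{l\le j}\|b_l\|_{L^1}$. Then $b=\sum_jb_j$ has $\|b\|_{\BMO}\le2$, and $T_b^kf_j=T_{b_j}^kf_j$ on $Q_j$ by \eqref{eq:Binomial}. The same argument applies to $\Phi_{T,p}$.
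\end{rem}

\subsection{Proof of Theorem \ref{thm:Matrix}}

For a positive definite matrix function $W$ on $\R$, with $W$ and $W^{-1}$ locally integrable, let
$$
\|f\|_{L^2(W)}^2=\int(Wf,f)\qquad\text{and}\qquad[W]_{A_2}=\sup_I\big\|\langle W\rangle_I^{1/2}\langle W^{-1}\rangle_I^{1/2}\big\|^2.
$$
The quantity under the supremum is increasing in each of the two averages. We use two known results for $2\times2$ weights. First, $\|H\|_{L^2(W)\to L^2(W)}\lesssim[W]_{A_2}^{3/2}$ by \cite{NPTV}. Second, by \cite{DPTV}, for every large $t$ there is $W$ with $[W]_{A_2}\le t$ and $\|H\|_{L^2(W)\to L^2(W)}\gtrsim t^{3/2}$.

\begin{proof}[Proof of Theorem \ref{thm:Matrix}]
Let $[W]_{A_2}\le t$. For each vector $e\ne0$, the scalar weights $(We,e)$ and $(W^{-1}e,e)$ have $A_2$ characteristic at most $t$; see \cite{NPTV}. Lemma \ref{lem:Exp}, applied to these weights, gives $[e^{2sb}W]_{A_2}\lesssim t$ for $|s|\le c/(2t)$. The upper bound follows from \eqref{eq:Cauchy} and truncation of $b$.

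For the lower bound, take the weight $W$ of \cite{DPTV}. Choose compactly supported vector functions $f$ and $g$, constant on the intervals of a grid, with
$$
\|f\|_{L^2(W)}\le1,\qquad\|g\|_{L^2(W^{-1})}\le1,\qquad\Big|\int(Hf,g)\Big|\gtrsim t^{3/2}.
$$
Replace $W$ by its average $\mathbb E_\delta W$ over this grid. Since $(\mathbb E_\delta W)^{-1}\le\mathbb E_\delta(W^{-1})$, the three inequalities persist, and the new weight has characteristic $\lesssim t$ as in Step 1 above. The diagonal terms in Step 2 vanish, because $\langle H\chi_P,\chi_P\rangle=0$. So there are nonoverlapping finite unions $A_1$ and $A_2$ of grid intervals with
$$
\Big|\int\big(H(f\chi_{A_1}),g\chi_{A_2}\big)\Big|\gtrsim t^{3/2}.
$$
Define $b$, $u$, and $h$ as in Step 3, with $A=A_2$ and $L=t$, and put $\widetilde W=uW$. The three cases of Step 3 give $[\widetilde W]_{A_2}\lesssim t$. We have $\|f\chi_{A_1}\|_{L^2(\widetilde W)}\le1$, and $h^2/u\le h$ gives $\|gh\|_{L^2(\widetilde W^{-1})}\le1$. Finally,
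$$
\int\big(H_b^k(f\chi_{A_1}),gh\big)=t^k\int\big(H(f\chi_{A_1}),gh\big)\longrightarrow c_1t^k\int\big(H(f\chi_{A_1}),g\chi_{A_2}\big)
$$
as $\eta\to0$. Hence $\|H_b^k\|_{L^2(\widetilde W)\to L^2(\widetilde W)}\gtrsim t^{k+3/2}$ for small $\eta$. Normalizing $b$ and replacing $t$ by $t/C$ gives the stated bound.
\end{proof}

\section*{Artificial Intelligence Statement}

This paper, including its proofs, was produced by an AI system. It has not been refereed.

\begin{thebibliography}{99}

\bibitem{B} S. M. Buckley, \emph{Estimates for operator norms on weighted spaces and reverse Jensen inequalities}, Trans. Amer. Math. Soc. \textbf{340} (1993), 253--272.

\bibitem{CPP} D. Chung, M. C. Pereyra, and C. P\'erez, \emph{Sharp bounds for general commutators on weighted Lebesgue spaces}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1163--1177.

\bibitem{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. \textbf{79} (1980), 249--254.

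\bibitem{CRW} R. R. Coifman, R. Rochberg, and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. (2) \textbf{103} (1976), 611--635.

\bibitem{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: Au-del\`a des graphes lipschitziens}, Ast\'erisque \textbf{193} (1991).

\bibitem{DPTV} K. Domelevo, S. Petermichl, S. Treil, and A. Volberg, \emph{The matrix $A_2$ conjecture fails, i.e. $3/2>1$}, arXiv:2402.06961.

\bibitem{H} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. (2) \textbf{175} (2012), 1473--1506.

\bibitem{HLMORSU} T. Hyt\"onen, M. Lacey, H. Martikainen, T. Orponen, M. Reguera, E. Sawyer, and I. Uriarte-Tuero, \emph{Weak and strong type estimates for maximal truncations of Calder\'on--Zygmund operators on $A_p$ weighted spaces}, J. Anal. Math. \textbf{118} (2012), 177--220.

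\bibitem{HP} T. Hyt\"onen and C. P\'erez, \emph{Sharp weighted bounds involving $A_\infty$}, Anal. PDE \textbf{6} (2013), 777--818.

\bibitem{HRT} T. Hyt\"onen, L. Roncal, and O. Tapiola, \emph{Quantitative weighted estimates for rough homogeneous singular integrals}, Israel J. Math. \textbf{218} (2017), 133--164.

\bibitem{L} A. K. Lerner, \emph{Quantitative weighted estimates for the Littlewood--Paley square function and Marcinkiewicz multipliers}, Math. Res. Lett. \textbf{26} (2019), 537--556.

\bibitem{LOP} A. K. Lerner, S. Ombrosi, and C. P\'erez, \emph{$A_1$ bounds for Calder\'on--Zygmund operators related to a problem of Muckenhoupt and Wheeden}, Math. Res. Lett. \textbf{16} (2009), 149--156.

\bibitem{LPR} T. Luque, C. P\'erez, and E. Rela, \emph{Optimal exponents in weighted estimates without examples}, Math. Res. Lett. \textbf{22} (2015), 183--201.

\bibitem{MRS} A. Mair, \'O. A. Ram\'irez, and C. B. Stockdale, \emph{Sharp weighted weak-type bounds for commutators of singular integrals}, arXiv:2609.31493.

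\bibitem{NPTV} F. Nazarov, S. Petermichl, S. Treil, and A. Volberg, \emph{Convex body domination and weighted estimates with matrix weights}, Adv. Math. \textbf{318} (2017), 279--306.

\bibitem{PR} C. P\'erez and I. P. Rivera-R\'ios, \emph{A lower bound for $A_p$ exponents for some weighted weak-type inequalities}, preprint, 2018.

\bibitem{PTV} C. P\'erez, S. Treil, and A. Volberg, \emph{On $A_2$ conjecture and corona decomposition of weights}, arXiv:1006.2630.

\bibitem{S1} E. T. Sawyer, \emph{A two weight weak type inequality for fractional integrals}, Trans. Amer. Math. Soc. \textbf{281} (1984), 339--345.

\bibitem{S2} E. T. Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. \textbf{308} (1988), 533--545.

\end{thebibliography}

\end{document}
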